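\documentclass[12pt]{amsart}
\usepackage{a4wide,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title[The excitation spectrum of the trapped Lieb-Liniger gas]
{The excitation spectrum of the trapped Lieb-Liniger gas in the
Thomas-Fermi regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the low-lying spectrum of $N$ bosons on the line with repulsive
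delta-function interactions in a harmonic trap, throughout the Thomas-Fermi
regime. The excitation energies converge, with multiplicities, to the levels
of free phonons with frequencies $\sqrt{n(n+1)/2}$, as predicted by superfluid
hydrodynamics. Bose-Einstein condensation is not used. It is also shown that
for every $N\geq2$ and every positive coupling the second excitation energy
lies strictly between $\sqrt3$ and $2$ times the trap frequency. Both
constants are optimal. The proofs rest on a sum of squares formula, which we
derive using Dunkl type operators.
\end{abstract}

\maketitle

\section{Introduction}

Ultracold bosons in a long and thin trap are described by the Hamiltonian
\begin{equation}\label{H}
H_N=\frac12\sum_{i=1}^N\bigl(-\partial_i^2+x_i^2\bigr)
+c\sum_{i<j}\delta(x_i-x_j),\qquad c>0,
\end{equation}
see \cite{LSY,SY} for derivations from three dimensions. Without the trap this
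is the model of Lieb and Liniger \cite{LL}, which is solved by the Bethe
ansatz. With the trap no exact solution is known for $N\geq3$. In this paper we
find the excitation energies of $H_N$ in the Thomas-Fermi regime
\begin{equation}\label{TF}
Nc\to\infty,\qquad c^2/N\to0.
\end{equation}
The first condition says that the cloud is much longer than the oscillator
length. The second says that the coupling is small compared to the density.

The collective oscillations of trapped Bose gases were computed from superfluid
hydrodynamics by Stringari \cite{St}. In the regime \eqref{TF} this gives the
frequencies
\begin{equation}\label{omega}
\omega_n=\sqrt{n(n+1)/2},\qquad n\geq1,
\end{equation}
see Ho and Ma \cite{HM} and Menotti and Stringari \cite{MS}. The mode $n=1$ is
the motion of the center of mass. The mode $n=2$ is the breathing mode, which
has been measured in \cite{Mo,Ha}. When $c$ increases from $0$ to $\infty$, the
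breathing frequency is observed to drop from $2$ towards $\sqrt3$ and then to
return to $2$. The many-body calculations in \cite{MS,GAZ} use sum rules, which
bound the frequency only from above.

Rigorous results on the excitation spectrum of trapped bosons are based on
Bogoliubov theory. They cover the mean-field regime \cite{GS,LNSS} and the
Gross-Pitaevskii regime \cite{NT,BSS}. In both regimes the effective coupling,
here $Nc$, stays bounded. On a torus some growth of the effective coupling is
allowed \cite{DN,BCS}. For trapped gases in a Thomas-Fermi regime, Dimonte and
Giacomelli \cite{DG} prove condensation in three dimensions under restrictions
on that growth, and they leave the excitation spectrum open. The Thomas-Fermi
limit of the linearized Gross-Pitaevskii equation, which is a one-body problem,
is studied in \cite{GP}. In the regime \eqref{TF}, Lieb, Seiringer and Yngvason
\cite{LSY} have determined the ground state energy and density to leading order.

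Two things make the excitation spectrum harder. The ground state energy is of
order $N^{5/3}c^{2/3}$, while the excitation energies are of order one.
Moreover, phase fluctuations are expected to destroy the condensate when
$c^2/N$ tends to zero slowly \cite{PSW}. Bogoliubov theory then loses its
starting point.

Our main result, Theorem \ref{main}, confirms the hydrodynamic prediction in
the whole regime \eqref{TF}. For each $j$, the $j$th excitation energy of $H_N$
converges to the $j$th smallest of the numbers $\sum_n\nu_n\omega_n$ with
$\nu_n\in\mathbb Z_{\geq0}$, counted with multiplicities. In particular there
are no low-lying excitations other than phonons. We also prove that the second
excitation energy lies strictly between $\sqrt3$ and $2$ for all $N\geq2$ and
all $c>0$ (Theorem \ref{gap}). To our knowledge neither the limit nor the lower
bound $\sqrt3$ was known. We obtain no rate of convergence, and we do not
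determine the limiting spectrum when $c^2/N$ stays away from zero.

The proofs do not expand the energy. We conjugate $H_N$ by its ground state
$\psi$ and work with the resulting diffusion operator $L$. Applying to $\psi$
the Dunkl type operators with step functions of \cite{Po,MW,EOS,HS} produces a
vector field $p$ satisfying $Lp=x$. Its Jacobian defines a continuous positive
matrix $\tau$, in which the delta-functions have cancelled. We then write the
quadratic form of $L^3$ as a sum of three nonnegative terms
(Proposition \ref{squares}). For one-body observables this is the cubic sum
rule \cite{BLM}. It holds for all observables, however, and so it also gives
lower bounds on eigenvalues.

We use several further ideas from the literature. The matrix $\tau$ is a Stein
kernel, and Lemma \ref{ibp}(2) is related to the variance inequalities of
\cite{Ca}. Differentiating the eigenvalue equation of $L$ is the method of
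Helffer and Sj\"ostrand \cite{HSj}. The proof of Proposition \ref{convex}
follows Korevaar's concavity maximum principle \cite{Ko}. Proposition
\ref{profile} uses the box method as in \cite{LSY}. Gaussian limits were
deduced from approximate eigenfunctions of a diffusion in \cite{LLW}.

\section{The ground state}

In this section $N\geq2$ and $c>0$ are arbitrary. We construct the matrix
$\tau$, show that it is positive, and derive the integration by parts formulas
on which the later sections rely.

\subsection{Notations}
All functions are real valued. We write $(\cdot,\cdot)$ for the scalar product
of $\R^N$, $e_i$ for the standard basis, and $\alpha_{ij}=e_i-e_j$. The
operator $H_N$ is defined on $L^2(\R^N)$ by its quadratic form. It has compact
resolvent and commutes with permutations. Set
\[
h(x)=\frac c2\sum_{i<j}|x_i-x_j|,\qquad S=\nabla h.
\]
Then $|S|$ is constant almost everywhere, $\sum_iS_i=0$, and
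\begin{equation}\label{Hessh}
\Hess h=c\sum_{i<j}\delta(x_i-x_j)\,\alpha_{ij}\alpha_{ij}^T.
\end{equation}
In particular the interaction in \eqref{H} equals $\frac12\Delta h$.

Let $E_N$ be the lowest eigenvalue of $H_N$ and $\psi$ a corresponding
eigenfunction. Then $e^{-h}\psi$ solves an elliptic equation with locally
bounded coefficients, so it lies in $W^{2,r}_{\loc}$ for all $r<\infty$.
Harnack's inequality, applied to $|\psi|$, shows that $E_N$ is simple and that
we may take $\psi>0$. Hence $\psi$ is symmetric and even. We normalize it in
$L^2$ and put
\[
\Phi=h-\log\psi,\qquad p=\nabla\Phi,\qquad b=\nabla\log\psi=S-p.
\]
The eigenvalue equation becomes
\begin{equation}\label{HJ}
\tfrac12\Delta\Phi=E_N-\tfrac12|x|^2+\tfrac12|b|^2.
\end{equation}

We write $\E$ for the expectation with respect to $\psi^2dx$. The scalar
product and norm of $L^2(\psi^2dx)$ are denoted by $\langle\cdot,\cdot\rangle$
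and $\|\cdot\|$, also for vector valued functions. Multiplication by $\psi$
identifies $H_N-E_N$ with the Markov generator
\[
L=-\tfrac12\Delta-(b,\nabla),\qquad\text{with form}\quad
\cE(G,G')=\tfrac12\E(\nabla G,\nabla G').
\]
Put $\cE(G)=\cE(G,G)$. Dropping nonnegative terms from $H_N$ gives
\begin{equation}\label{Agmon}
\cE(G)\geq\E\bigl[(\tfrac12|x|^2-E_N)G^2\bigr],\qquad
\cE(G)\geq\E\bigl[(\tfrac12x_i^2-E_N+E_{N-1})G^2\bigr].
\end{equation}

The \emph{excitation energies} $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$
are the eigenvalues of $L$ on symmetric functions, repeated according to
multiplicity. Let $\cV_\Lambda$ be the span of the symmetric eigenfunctions
with eigenvalue at most $\Lambda$.

\subsection{Dunkl type operators}
Let $s_{ij}$ be the transposition of $x_i$ and $x_j$. The operators
\[
D_i=\partial_i-\frac c2\sum_{j\neq i}\sgn(x_i-x_j)s_{ij}
\]
formally commute with the Hamiltonian without trap, cf.\ \cite{Po,MW,EOS,HS}.
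With the trap one has $[H_N,D_i]=-x_i$ instead. Since
$p_i=-\psi^{-1}D_i\psi$, this suggests part (1) of the next proposition, which
we prove directly.

\begin{prop}\label{Dunkl}
\begin{enumerate}
\item $\Phi\in W^{3,r}_{\loc}$ for all $r<\infty$, and $Lp_i=x_i$.
\item The vector field $q=p-x$ is bounded, $\sum_iq_i=0$, and $(S,p)=h(p)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We have $|b|^2=|S|^2-2(S,p)+|p|^2$ and
\[
(S,p)=\frac c2\sum_{i<j}\sgn(x_i-x_j)(p_i-p_j).
\]
The continuous function $p_i-p_j\in W^{1,r}_{\loc}$ vanishes for $x_i=x_j$.
Hence $(S,p)\in W^{1,r}_{\loc}$, with $\partial_i(S,p)=(S,\nabla p_i)$. The
right hand side of \eqref{HJ} thus lies in $W^{1,r}_{\loc}$, so
$\Phi\in W^{3,r}_{\loc}$. Differentiating \eqref{HJ} gives
$\frac12\Delta p_i=-x_i-(b,\nabla p_i)$.

(2) Since $Lx_i=-b_i$, we have $(L+1)q_i=S_i$ locally. Also
$q=S-b-x$ is square integrable. A square integrable local solution of
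$(L+1)G=0$ vanishes, because
$\cE(\chi G)+\|\chi G\|^2=\frac12\E[G^2|\nabla\chi|^2]$ for every cutoff
function $\chi$. Therefore $q_i=(L+1)^{-1}S_i$. This gives $\sum_iq_i=0$, and
$q$ is bounded because the resolvent is Markovian.

The function $q_i-q_j$ vanishes for $x_i=x_j$, and
$(L+1)(q_i-q_j)=S_i-S_j\geq0$ on the half-space $x_i>x_j$. Testing against its
negative part on this half-space shows that $q_i\geq q_j$ there. So the
coordinates of $p$ are ordered as those of $x$, and $(S,p)=h(p)$.
\end{proof}

It follows that $b=-x+O(1)$ and that $\psi$ has Gaussian decay. We call $G$
\emph{tame} if, for every $r<\infty$, its $W^{2,r}$-norm on the unit ball
around $x$ grows at most polynomially in $|x|$. Tame functions lie in the
domain of $L$. By interior elliptic estimates \cite[Thm. 9.11]{GT}, applied on
balls of radius $(1+|x|)^{-1}$, a function $G\in H^1_{\loc}$ is tame as soon as
$G$ and $LG$ are polynomially bounded. In particular $p_i$ is tame. Hence
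\[
\tau:=\tfrac12\Hess\Phi
\]
is continuous and polynomially bounded.

\subsection{Convexity}

\begin{prop}\label{convex}
$\tau\geq\frac12$ as a symmetric matrix.
\end{prop}
\begin{proof}
We have to show that $\Theta=\Phi-\frac12|x|^2$ is convex. It is a $C^2$
function with bounded gradient $q$. By \eqref{HJ} and Proposition
\ref{Dunkl}(2),
\begin{equation}\label{HJ2}
\tfrac12\Delta\Theta=(x,q)+\tfrac12|q|^2-h(x+q)+\mathrm{const}.
\end{equation}
Fix $0<\eps<\frac12$ and $0<\delta\leq1$. Write $z=\frac12(x+y)$ and $d=x-y$.
Since $\Theta$ is Lipschitz, the function
\[
K(x,y)=\Theta(x)+\Theta(y)-2\Theta(z)+\eps|d|^2+\delta|z|^2
\]
satisfies $K\geq-C|d|+\eps|d|^2+\delta|z|^2$. So it attains its minimum. At a
minimum point,
\[
q(x)=q(z)-2\eps d-\delta z,\qquad q(y)=q(z)+2\eps d-\delta z,
\]
and second derivatives in the directions $(e_i,e_i)$ give
\[
\Delta\Theta(x)+\Delta\Theta(y)-2\Delta\Theta(z)\geq-2N\delta.
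\]
Since $h$ is convex and Lipschitz,
\[
h(x+q(x))+h(y+q(y))\geq2h(z+q(z))-C\delta|z|.
\]
Substituting these relations in \eqref{HJ2} we obtain
\[
-N\delta\leq-2\eps(1-2\eps)|d|^2-\delta|z|^2+C\delta|z|.
\]
Hence $|d|^2=O(\delta)$, and $\liminf_{\delta\downarrow0}\min K\geq0$. Letting
first $\delta$ and then $\eps$ tend to zero shows that $\Theta$ is midpoint
convex.
\end{proof}

Symmetric functions are determined by their restrictions to the chamber
$x_1<\cdots<x_N$. There $h$ is linear, so $\Hess(-\log\psi^2)=4\tau\geq2$. We
recall two standard facts about a probability density $e^{-W}$ on a convex open
set, assuming $\Hess W\geq Q$ for a constant positive definite matrix $Q$. The
Brascamp-Lieb inequality \cite{BL} states that
\begin{equation}\label{BL}
\Var G\leq\E(\nabla G,Q^{-1}\nabla G).
\end{equation}
If $Q=2$, then the logarithmic Sobolev inequality
$\mathrm{Ent}(G^2)\leq\E|\nabla G|^2$ holds as well. It implies
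hypercontractivity and Gaussian concentration, see \cite[Ch. 5]{BGL}. We thus
have the following.

\begin{cor}\label{func}
The following hold for symmetric functions, uniformly in $N$ and $c$.
\begin{enumerate}
\item $\Var G\leq\cE(G)$.
\item If $\|G\|$ and $\cE(G)$ are bounded, then $G^2$ is uniformly integrable.
\item $\|f\|_{L^4}\leq C_\Lambda\|f\|$ for $f\in\cV_\Lambda$.
\item The centered moments of a Lipschitz function are bounded in terms of its
Lipschitz constant.
\end{enumerate}
\end{cor}

\subsection{Integration by parts}
A \emph{test function} is a locally Lipschitz function $G$ such that $G$ and
$\nabla G$ are polynomially bounded. We put
\[
\Gamma(G)=(\nabla G,\tau\nabla G),\qquad \cA(G)=\E\,\Gamma(G)\geq\cE(G).
\]
A \emph{field} is a vector $\eta=(\eta_1,\ldots,\eta_N)$ of test functions
which is equivariant under permutations. We write
$\cA(\eta)=\sum_i\cA(\eta_i)$.

We will often use \emph{sorted coordinates}. This means that we restrict all
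objects to the chamber $x_1<\cdots<x_N$ and extend them symmetrically, so that
indices refer to ranks. In sorted coordinates a field is the same as a vector
of symmetric test functions with $\eta_k=\eta_{k+1}$ on the wall
$x_k=x_{k+1}$. In these coordinates we set
\[
v_k=e_{k+1}+\cdots+e_N,\qquad Y_k=x_{k+1}+\cdots+x_N.
\]

\begin{lem}\label{ibp}
Let $G$ be a test function and $v\in\R^N$.
\begin{enumerate}
\item $\E(v,\tau\nabla G)=\E[(v,x)G]$.
\item If $y\geq0$ and $G$ vanishes on $\{(v,x)\leq y\}$, then
\[
\E\Bigl[\frac{(v,x)}{(v,x)-y}\,G^2\Bigr]\leq\cA(G).
\]
\item If $G$ is symmetric and vanishes on the wall $x_k=x_{k+1}$, then in
sorted coordinates $\E(v_k,\tau\nabla G)=\E[Y_kG]$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) is the weak form of $L(v,p)=(v,x)$.

(2) Let $\ell=((v,x)-y)_++\eps$. Almost everywhere we have
\[
\bigl(v,\tau\nabla(G^2/\ell)\bigr)
=2(G/\ell)(v,\tau\nabla G)-(G/\ell)^2(v,\tau v)\leq\Gamma(G).
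\]
Apply (1) to $G^2/\ell$ and let $\eps\downarrow0$.

(3) Let $I$ be a set of $N-k$ labels, and let $\Omega_I$ be the region where
these particles lie to the right of all others. Then $G1_{\Omega_I}$ is a test
function. Apply (1) to it with $v=\sum_{i\in I}e_i$, and sum over $I$.
\end{proof}

\section{The breathing frequency}

In this section we prove the sum of squares formula. We use it to locate the
second excitation energy for all $N\geq2$ and $c>0$.

\subsection{A sum of squares formula}
Call a symmetric function $G$ \emph{admissible} if $G$ and all $\partial_iG$
are tame. Smooth symmetric functions with polynomially bounded derivatives are
admissible. The operator $L$ acts componentwise on vectors.

\begin{lem}\label{adm}
\begin{enumerate}
\item If $G$ is symmetric and tame and $\eta=\nabla G$, then
$\nabla(LG)=L\eta+2\tau\eta$ in the sense of distributions.
\item Symmetric eigenfunctions of $L$ are admissible.
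\end{enumerate}
\end{lem}
\begin{proof}
(1) The vector $b$ has locally bounded variation, with derivative
$\Hess h-2\tau$, and $\eta$ is continuous and in $W^{1,r}_{\loc}$. The product
rule gives $\nabla(LG)=L\eta+2\tau\eta-(\Hess h)\eta$. The last term vanishes
by \eqref{Hessh}, since $(\alpha_{ij},\eta)=0$ for $x_i=x_j$.

(2) Let $Lf=\lambda f$. Then $f$ is locally bounded. Put $W=(1+|x|^2)^m$ with
$2m>\lambda$. Outside a large ball we have $(L-\lambda)W\geq0$ and
$\frac12|x|^2-E_N>\lambda$. For large $C$ the function $G=(\pm f-CW)_+$
vanishes on this ball, and therefore $\cE(G)\leq\lambda\|G\|^2$. By
\eqref{Agmon}, $G=0$. Thus $f$ is polynomially bounded, hence tame. By (1),
$L\nabla f=(\lambda-2\tau)\nabla f$ is polynomially bounded, so $\partial_if$
is tame too.
\end{proof}

\begin{prop}\label{squares}
Let $G$ be admissible and $\eta=\nabla G$. Then
\begin{equation}\label{sos}
\|\nabla(LG)\|^2=\|\eta\|^2+2\cA(\eta)+\|L\eta\|^2.
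\end{equation}
\end{prop}
\begin{proof}
Differentiating $Lp=x$ gives the distributional identity
\[
L\tau+2\tau^2=\tfrac12+\tau\Hess h.
\]
Pair its $(i,j)$ entry with $\eta_i\eta_j\psi^2$ and sum over $i$ and $j$. This
is allowed because $p$ and $\eta$ are tame and $\psi$ has Gaussian decay. The
term with $\Hess h$ drops out as before, so
\[
\sum_{i,j}\cE(\tau_{ij},\eta_i\eta_j)=\tfrac12\|\eta\|^2-2\|\tau\eta\|^2.
\]
Since $\partial_k\eta=\nabla\eta_k$, it follows that
\begin{align*}
4\langle L\eta,\tau\eta\rangle
&=2\sum_k\E(\partial_k\eta,\tau\partial_k\eta)
+2\sum_k\E\bigl(\partial_k\eta,(\partial_k\tau)\eta\bigr)\\
&=2\cA(\eta)+2\sum_{i,j}\cE(\tau_{ij},\eta_i\eta_j)
=2\cA(\eta)+\|\eta\|^2-4\|\tau\eta\|^2.
\end{align*}
Now expand $\|\nabla(LG)\|^2=\|L\eta+2\tau\eta\|^2$.
\end{proof}

\subsection{The first two excitation energies}

\begin{thm}\label{gap}
For all $N\geq2$ and $c>0$ we have $\lambda_1=1$ and $\sqrt3<\lambda_2<2$.
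\end{thm}
\begin{proof}
Put $\bar x=N^{-1}\sum_ix_i$. Proposition \ref{Dunkl}(2) gives
$\sum_ib_i=-N\bar x$, so $L\bar x=\bar x$.

Let $f$ be a symmetric eigenfunction with eigenvalue $\lambda$, orthogonal to
$1$ and $\bar x$, and let $\eta=\nabla f$. The symmetric function
$\sum_i\eta_i$ has mean $2N\cE(f,\bar x)=0$. By Corollary \ref{func}(1),
\[
\cA\Bigl(\sum_i\eta_i\Bigr)\geq\Bigl\|\sum_i\eta_i\Bigr\|^2.
\]
The function $\eta_i-\eta_j$ vanishes for $x_i=x_j$. Apply Lemma \ref{ibp}(2),
with $y=0$ and $v=\pm\alpha_{ij}$, to its restrictions to the two half-spaces.
This gives
\[
\cA(\eta_i-\eta_j)\geq\|\eta_i-\eta_j\|^2.
\]
We add these inequalities over $i<j$, using
$N|\eta|^2=(\sum_i\eta_i)^2+\sum_{i<j}(\eta_i-\eta_j)^2$ and the same identity
for the quadratic form $\cA$. The result is $\cA(\eta)\geq\|\eta\|^2$. So
\eqref{sos} yields
\[
\lambda^2\|\eta\|^2\geq3\|\eta\|^2+\|L\eta\|^2.
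\]
If $L\eta=0$ then $\eta$ is constant, and $f$ lies in the span of $1$ and
$\bar x$, which is excluded. Hence $\lambda>\sqrt3$. This proves that
$\lambda_1=1$ and $\lambda_2>\sqrt3$.

For the upper bound let $G$ be $\frac12\sum_i(x_i-\bar x)^2$ minus its mean. It
is orthogonal to $1$ and, by parity, to $\bar x$. Its gradient has components
$\eta_i=x_i-\bar x$, and $L\eta_i=-(b_i+\bar x)$. By Lemma \ref{ibp}(1),
$\cA(\eta)=\|\eta\|^2$. Hence
\[
\lambda_2^2\leq\frac{\|\nabla(LG)\|^2}{\|\nabla G\|^2}
=3+\frac{\E|b|^2-N\E\bar x^2}{\E|x|^2-N\E\bar x^2}.
\]
Let $U>0$ be the interaction energy of $\psi$, so that
$E_N=\frac12\E|b|^2+\frac12\E|x|^2+U$. Lemma \ref{ibp}(1) and \eqref{HJ} give
$\E|x|^2=\E\tr\tau=\E|b|^2+U$. So the last fraction is less than $1$.
\end{proof}

\begin{rema}
Both constants are optimal. For fixed $N$ and $c\downarrow0$ we have
$\lambda_2\to2$, the value for the ideal gas. In the regime \eqref{TF} we have
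$\lambda_2\to\sqrt3$ by Theorem \ref{main} below.
\end{rema}

\section{Phonons in the Thomas-Fermi regime}

In this section we fix a sequence of pairs $(N,c)$ satisfying \eqref{TF}. All
limits are taken along this sequence, and constants $C$ do not depend on $N$ or
$c$. We first construct an approximate eigenfunction for each frequency
$\omega_n$. We then show that polynomials in these functions exhaust the
low-lying spectrum.

\subsection{The density profile}
Put
\[
R=(3Nc/2)^{1/3},\qquad\gamma=cR/N.
\]
Then \eqref{TF} says that $R\to\infty$ and $\gamma\to0$. It implies
$N\to\infty$. Note that $cN=\frac23R^3$, $c^2=\frac23\gamma R^2$ and
$\gamma=\frac23R^4/N^2$. The limiting density and pressure are
\[
\varrho(t)=\tfrac34(1-t^2)_+,\qquad
P(t)=\int_t^\infty s\varrho(s)\,ds=\tfrac13\varrho(t)^2.
\]
Define $t_k\in[-1,1]$ by $\int_{-1}^{t_k}\varrho=k/N$. In sorted coordinates
set
\[
Z=\Bigl(\frac1N\sum_{k=1}^N(x_k/R-t_k)^2\Bigr)^{1/2}.
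\]
The following leading order statements are of the kind proved in \cite{LSY}. We
include a proof of the form that we need.

\begin{prop}\label{profile}
\begin{enumerate}
\item $E_N=(\frac3{10}+o(1))NR^2$ and $\E|b|^2=o(NR^2)$.
\item $\|Z\|\to0$.
\item $E_N-E_{N-1}\leq(\frac12+o(1))R^2$.
\end{enumerate}
\end{prop}
\begin{proof}
A product state with one-particle density $R^{-1}u(x/R)$, where
$\sqrt u\in C_c^\infty$, has energy
$NR^2(\int(\frac12t^2u+\frac13u^2)+o(1))$. Letting $u$ approximate $\varrho$
gives the upper bound on $E_N$.

For the lower bound consider $n$ particles in $[0,\ell]$. Let $e(n)\geq0$ be
the bottom of the Neumann form $\frac14\int|\nabla\varphi|^2$ plus the
interaction. The vector field
\[
\Xi_i=2c\sum_{j\neq i}\bigl(1_{x_j<x_i}-x_i/\ell\bigr)
\]
has vanishing normal component on the boundary of the cube, and
$|\Xi_i|\leq2cn$. Expanding $\frac14\int|\nabla\varphi-\Xi\varphi|^2\geq0$ and
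integrating by parts, we get
\[
e(n)\geq\frac{c}{2\ell}\,n(n-1)-c^2n^3.
\]
Choose $\bar n=\lceil\gamma^{-1/4}\rceil$ and $\ell=\bar nR/N$. Then
$\bar n\to\infty$, $\gamma\bar n^2\to0$, $\ell/R\to0$ and
$c/(2\ell)=R^2/(3\bar n)$. For $n\leq6\bar n$ we use the bound just obtained.
For $n>6\bar n$ we use
$e(n)\geq\lfloor n/(6\bar n)\rfloor e(6\bar n)\geq ne(6\bar n)/(12\bar n)$.
Uniformly in $n$ this gives
\[
e(n)\geq nR^2\bigl(\min(n/(3\bar n),1)-o(1)\bigr).
\]

Divide $\R$ into intervals of length $\ell$. Let $u(t)$ be the number of
particles in the interval containing $Rt$, divided by $\bar n$. This is a
random probability density. Keep half of the kinetic energy and use the other
half in the intervals. Then
\[
E_N\geq\tfrac14\E|b|^2
+NR^2\Bigl(\E\int\bigl(\tfrac12t^2u+u\min(u/3,1)\bigr)dt-o(1)\Bigr).
\]
Here $|x|^2$ has been replaced by $NR^2\int t^2u$, which is allowed since
$\ell/R\to0$ and $\E|x|^2=O(NR^2)$. The integral equals
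$\frac3{10}+\int D(t,u(t))\,dt$, where
\[
D(t,z)=z\min(z/3,1)+\tfrac12(t^2-1)z+\tfrac13\varrho(t)^2.
\]
For $z\leq3$ we have $D=\frac13(z-\varrho)^2+\frac12(t^2-1)_+z$. For $z>3$ we
have $D\geq\frac12(1+t^2)z$. Comparison with the upper bound proves (1), and it
shows that $\E\int(1+t^2)|u-\varrho|\,dt\to0$.

Consequently the quadratic Wasserstein distance between $\varrho\,dt$ and the
empirical measure of the $x_i/R$ tends to zero in $L^2$. On the line this
distance is the $L^2$-distance of the quantile functions. This proves (2).

For (3) take $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$. As a trial
function for $H_N$ use the ground state of $H_{N-1}$ times
$R^{-1/2}\chi(x_N/R)$. Part (2) applies to $N-1$ particles as well, so
\[
E_N-E_{N-1}\leq R^2\Bigl(\int(\tfrac12t^2+\tfrac23\varrho)\chi^2\,dt+o(1)\Bigr)
=(\tfrac12+o(1))R^2.\qedhere
\]
\end{proof}

We note two consequences. First,
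\begin{equation}\label{Yk}
\max_k\bigl|Y_k/(NR)-P(t_k)\bigr|\leq Z+o(1).
\end{equation}
Second, \eqref{HJ} gives $0\leq\tr\tau\leq E_N+\frac12|b|^2$. Hence
\begin{equation}\label{trace}
\E\tr\tau=O(NR^2),\qquad\E[X\tr\tau]=o(NR^2)
\end{equation}
for every uniformly bounded sequence of random variables $X$ tending to zero in
probability.

\subsection{Linear statistics}
Let $u$ be a smooth function on $\R$ whose derivative has compact support. Let
$F^u$ be the symmetric function with mean zero and
\[
\partial_iF^u=N^{-1/2}u(x_i/R).
\]
It is admissible, and Lipschitz uniformly in $N$.

\begin{lem}\label{onebody}
\begin{enumerate}
\item $(NR^2)^{-1}\sum_i\E[g(x_i/R)\tau_{ii}]\to\int Pg$ for
$g\in C_c^\infty(\R)$.
\item $\|\nabla F^u\|^2\to\int\varrho u^2$ and
$\|\nabla(LF^u)\|^2\to\int\varrho u^2+2\int P(u')^2$.
\item $\E\max_k(v_k,\tau v_k)=o(N^2R^2)$ in sorted coordinates.
\end{enumerate}
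\end{lem}
\begin{proof}
(1) Let $g_1$ be a primitive of $g$. By Lemma \ref{ibp}(1) the left hand side
equals $N^{-1}\sum_i\E[(x_i/R)g_1(x_i/R)]$. This tends to
$\int t\varrho g_1=\int Pg$.

(2) The first limit follows from Proposition \ref{profile}(2). For
$\eta=\nabla F^u$ we have $\cA(\eta)\to\int P(u')^2$ by (1), and
\[
\|L\eta\|^2\leq C\bigl(R^{-4}+\E|b|^2/(NR^2)\bigr)\to0.
\]
Now apply \eqref{sos}.

(3) Let $\delta>0$. Choose finitely many smooth $\chi_a:\R\to[0,1]$ such that
each indicator $1_{(s,\infty)}$ with $|s|\leq1$ agrees with some $\chi_a$
outside an interval of length $\delta$. Put $V_a=N^{1/2}\nabla F^{\chi_a}$. For
admissible $G$, Lemma \ref{adm}(1) and $L\geq0$ give
\[
2\E(\nabla G,\tau\nabla G)\leq\|\nabla G\|\,\|\nabla(LG)\|.
\]
Hence $\E(V_a,\tau V_a)=O(N)$ by (2). Furthermore
\[
\max_k(v_k,\tau v_k)\leq2\sum_a(V_a,\tau V_a)
+2\tr\tau\cdot\max_k\min_a|v_k-V_a|^2,
\]
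and the last maximum is at most $N\min(1,2\delta+C_\delta Z^2+o(1))$. By
\eqref{trace} the expectation of the right hand side is at most
$(C\delta+o(1))N^2R^2$.
\end{proof}

Let $u_n$ be the derivative of the Legendre polynomial of degree $n\geq1$,
normalized in $L^2(\varrho\,dt)$. The $u_n$ form an orthonormal basis of this
space. On $[-1,1]$ they satisfy the Gegenbauer equation
\[
-(Pu_n')'=\kappa_n\varrho u_n,\qquad\kappa_n=\tfrac14(n-1)(n+2).
\]
Note that $\int P(u_n')^2=\kappa_n$ and $1+2\kappa_n=\omega_n^2$. We modify
$u_n$ outside $[-1,1]$ so that $u_n\in C_c^\infty(\R)$, and we set
$F_n=F^{u_n}$.

\begin{lem}\label{flux}
Fix $n$. Uniformly over all fields $\eta$,
\[
\kappa_n\langle\nabla F_n,\eta\rangle
\leq\bigl(\kappa_n^{1/2}+o(1)\bigr)\cA(\eta)^{1/2}+o(1)\|\eta\|.
\]
\end{lem}
\begin{proof}
We use sorted coordinates. Let $g\in C_c^\infty(-1,1)$ and put
\[
g^\sharp=-(Pg)'/\varrho=tg-Pg'/\varrho,\qquad
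\sigma_k=\frac{g(t_k)}{R\sqrt N}\quad(0\leq k\leq N).
\]
Then $\sigma_0=\sigma_N=0$ and, uniformly in $k$,
\[
\sigma_k':=\sigma_k-\sigma_{k-1}
=R^{-1}N^{-3/2}\bigl((g'/\varrho)(t_k)+o(1)\bigr).
\]
Apply Lemma \ref{ibp}(3) to $\sigma_k(\eta_{k+1}-\eta_k)$ and sum by parts.
This gives
\begin{equation}\label{fluxid}
\sum_{k=1}^N\E\bigl[(\sigma_{k-1}x_k-\sigma_k'Y_k)\eta_k\bigr]
=\sum_{k=1}^N\E\bigl(\sigma_{k-1}e_k-\sigma_k'v_k,\,\tau\nabla\eta_k\bigr).
\end{equation}
By Proposition \ref{profile}(2) and \eqref{Yk}, the vector with components
$\sigma_{k-1}x_k-\sigma_k'Y_k$ differs from $N^{-1/2}(g^\sharp(t_k))_k$ by a
vector whose norm $\|\cdot\|$ tends to zero.

We estimate the right hand side of \eqref{fluxid} by the Cauchy-Schwarz
inequality for $\tau$. By Lemma \ref{onebody}(3),
\[
\sum_k(\sigma_k')^2\,\E(v_k,\tau v_k)\to0.
\]
The empirical measure converges to $\varrho\,dt$, and $\varrho$ is positive on
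$(-1,1)$. Since the $x_k$ are ordered, it follows that
$\max_k|g(t_{k-1})-g(x_k/R)|\to0$ in probability. Hence \eqref{trace} and
Lemma \ref{onebody}(1) give
\[
\sum_k\sigma_{k-1}^2\,\E\tau_{kk}\to\int Pg^2.
\]
Altogether,
\[
\kappa_n\langle\nabla F_n,\eta\rangle
\leq\Bigl(\int Pg^2+o(1)\Bigr)^{1/2}\cA(\eta)^{1/2}
+\bigl(\|g^\sharp-\kappa_nu_n\|_{L^2(\varrho\,dt)}+o(1)\bigr)\|\eta\|.
\]
Now take $g=\chi u_n'$. Here $\chi\in C_c^\infty(-1,1)$ equals $1$ for
$|t|\leq1-\eps$ and satisfies $0\leq\chi\leq1$ and $|\chi'|\leq C/\eps$. Then
$\int Pg^2\leq\kappa_n$. Moreover
$g^\sharp=\kappa_n\chi u_n-\frac13\varrho\chi'u_n'$ is bounded uniformly in
$\eps$, so it tends to $\kappa_nu_n$ in $L^2(\varrho\,dt)$ as
$\eps\downarrow0$.
\end{proof}

\begin{prop}\label{approx}
$\|(L-\omega_n)F_n\|\to0$ for every $n\geq1$.
\end{prop}
\begin{proof}
Expand $F_n=\sum_{j\geq1}a_jf_j$ in orthonormal symmetric eigenfunctions, and
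put $\nu=\sum_j2\lambda_ja_j^2\delta_{\lambda_j}$. By Lemma \ref{onebody}(2),
\[
\int d\nu\to1,\qquad\int\lambda^2\,d\nu\to\omega_n^2.
\]
Let $G$ be admissible and $\eta=\nabla G$. Lemma \ref{flux}, the Cauchy-Schwarz
inequality and \eqref{sos} give, uniformly in $G$,
\begin{align*}
\omega_n^2\langle\nabla F_n,\eta\rangle
&\leq(1+o(1))\|\eta\|+\bigl(2\kappa_n^{1/2}+o(1)\bigr)\cA(\eta)^{1/2}\\
&\leq(\omega_n+o(1))\bigl(\|\eta\|^2+2\cA(\eta)\bigr)^{1/2}
\leq(\omega_n+o(1))\|\nabla(LG)\|.
\end{align*}
Take $G=\sum_{j\leq J}\lambda_j^{-2}a_jf_j$. Then both
$\langle\nabla F_n,\eta\rangle$ and $\|\nabla(LG)\|^2$ equal
$\sum_{j\leq J}2\lambda_j^{-1}a_j^2$. Letting $J\to\infty$ we find
\[
\int\lambda^{-2}\,d\nu\leq\omega_n^{-2}+o(1).
\]
Hence $\int(\lambda/\omega_n-\omega_n/\lambda)^2d\nu\to0$. The integrand is at
least $(\lambda-\omega_n)^2/\omega_n^2$, and $\nu$ is supported in
$[1,\infty)$. Therefore
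\[
\|(L-\omega_n)F_n\|^2=\int\frac{(\lambda-\omega_n)^2}{2\lambda}\,d\nu\to0.
\qedhere
\]
\end{proof}

\subsection{Gradients of eigenfunctions}
We show next that the gradient of a low-lying eigenfunction is a slowly varying
function of the rank. Fix $\Lambda>0$. Let $f\in\cV_\Lambda$ with
$\|f\|\leq1$, and let $\eta=\nabla f$. By \eqref{sos},
\begin{equation}\label{bounds}
\|\eta\|^2\leq2\Lambda,\qquad\cA(\eta)\leq\Lambda^3.
\end{equation}
The map $z\mapsto\widetilde z:=z/\sqrt{1+|z|^2}$ on $\R^N$ is equivariant and
$1$-Lipschitz, so it does not increase $\cA$. The field
$\zeta=\widetilde\eta$ thus satisfies $|\zeta|\leq1$ and
$\cA(\zeta)\leq\Lambda^3$.

In this subsection we use sorted coordinates. Constants may depend on
$\Lambda$, and all estimates are uniform in $f$. We treat the extreme ranks and
the bulk separately.

\begin{lem}\label{edge}
The mean of $\sum_{k>(1-\theta^2)N}\zeta_k^2$ is at most $o(1)$ plus a quantity
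which depends only on $\theta$ and $\Lambda$ and tends to zero as
$\theta\downarrow0$. The same holds for $\sum_{k\leq\theta^2N}\zeta_k^2$.
\end{lem}
\begin{proof}
By reflection it suffices to treat the first sum. Let $\theta>0$ be small.
There is a rank $k_0$ between $(1-\theta)N$ and $(1-\theta/2)N$ with
\[
\|\zeta_{k_0}\|^2+\cA(\zeta_{k_0})\leq C/(\theta N).
\]
Define a field $G$ by $G_k=\zeta_k-\zeta_{k_0}$ for $k>k_0$ and $G_k=0$
otherwise. Then $\cA(\widetilde G)\leq\cA(G)\leq C$, with $C$ independent of
$\theta$. Distinguishing the cases $|G|\leq1$ and $|G|>1$, we find
\begin{equation}\label{edge1}
\E\sum_{k>(1-\theta^2)N}\zeta_k^2\leq4\|\widetilde G\|^2+C\theta+o(1).
\end{equation}

Define $d>0$ by $\int_{1-d}^1\varrho=3\theta$, and put $y=(1-d)R$. Choose a
smooth $\vartheta:\R\to[0,1]$ with bounded derivative, vanishing for
$t\leq1-d$, such that $\int\vartheta\varrho>2\theta$. Let
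\[
\chi=\beta\Bigl(N^{-1}\sum_i\vartheta(x_i/R)\Bigr),
\]
where $\beta:\R\to[0,1]$ is smooth, equal to $0$ below $\frac32\theta$ and
equal to $1$ above $2\theta$. With probability tending to one, $\chi=1$ and
$\nabla\chi=0$. Since $|\nabla\chi|^2\leq C_\theta/(NR^2)$, it follows from
\eqref{trace} that $\cA(\chi)\to0$. So the field $G'=\chi\widetilde G$
satisfies $\cA(G')\leq C+o(1)$ and $\|G'-\widetilde G\|\to0$.

For large $N$ we have $x_{k_0}>y$ wherever $\chi\neq0$. In the original
labelling, the component $G_i'$ therefore vanishes for $x_i\leq y$. Lemma
\ref{ibp}(2) with $v=e_i$ gives
\[
\sum_i\E\bigl[(G_i')^21_{x_i\leq(1+d)R}\bigr]\leq2d\,\cA(G').
\]
Next let $\vartheta_1:\R\to[0,1]$ be smooth, equal to $0$ below $1+d/2$ and
equal to $1$ above $1+d$. Apply the second inequality in \eqref{Agmon} to
$\vartheta_1(x_i/R)G_i'$ and use Proposition \ref{profile}(3). This gives
\[
(\tfrac12d-o(1))R^2\sum_i\E\bigl[(G_i')^21_{x_i\geq(1+d)R}\bigr]
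\leq2\cA(G')+C_\theta R^{-2}.
\]
Since $R\to\infty$, we conclude that $\|\widetilde G\|^2\leq Cd+o(1)$. As
$d\to0$ for $\theta\downarrow0$, the lemma follows from \eqref{edge1}.
\end{proof}

Choose $\theta^2=r_0<r_1<\cdots<r_J=1-\theta^2$ with $r_a-r_{a-1}\leq\eps$. We
call the sets of ranks $\{k:r_{a-1}N<k\leq r_aN\}$ \emph{blocks}. Write
$\zeta_B$ for the average of $\zeta_k$ over a block $B$.

\begin{lem}\label{bulk}
$\E\sum_B\sum_{k\in B}(\zeta_k-\zeta_B)^2\leq C_\theta\sqrt\eps+o(1)$.
\end{lem}
\begin{proof}
Let $k<l$ lie in a block $B$, and put $G=\zeta_l-\zeta_k$. Apply Lemma
\ref{ibp}(3) to $(\zeta_{j+1}-\zeta_j)G$ for $k\leq j<l$, and sum over $j$.
Since $v_j=v_k-\sum_{k<i\leq j}e_i$, the result is
\begin{equation}\label{bulk1}
\E[Y_kG^2]=\E(v_k,\tau\nabla(G^2))
+\sum_{k<i<l}\E\Bigl[x_i(\zeta_l-\zeta_i)G
-\bigl(e_i,\tau\nabla((\zeta_l-\zeta_i)G)\bigr)\Bigr].
\end{equation}
We divide \eqref{bulk1} by $|B|$ and sum over all pairs $k<l$ in $B$ and over
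all blocks.

Note that
\[
X:=\sum_B|B|^{-1}\sum_{k<l\in B}(\zeta_l-\zeta_k)^2
=\sum_B\sum_{k\in B}(\zeta_k-\zeta_B)^2\leq1.
\]
On the blocks $P(t_k)\geq P_\theta$, for a constant $P_\theta>0$. By
\eqref{Yk} the left hand sides add up to at least $NR(P_\theta\E X-o(1))$.

For the right hand sides put
\[
a_i=|\zeta_i|,\quad z_i=a_i+\Gamma(\zeta_i)^{1/2},\quad
s_i=|x_i|+\tau_{ii}^{1/2},\quad s_*=\max_k(v_k,\tau v_k)^{1/2}.
\]
The integrand on the right of \eqref{bulk1} is at most
\[
2s_*(a_k+a_l)(z_k+z_l)
+\sum_{i\in B}s_i\bigl((a_i+a_l)(z_k+z_l)+(z_i+z_l)(a_k+a_l)\bigr).
\]
Sum this over $k,l\in B$ and divide by $|B|$. By the Cauchy-Schwarz inequality
the result is at most
\[
8\bigl(s_*+|B|^{1/2}|s|\bigr)
\Bigl(\sum_{i\in B}a_i^2\Bigr)^{1/2}\Bigl(\sum_{i\in B}z_i^2\Bigr)^{1/2}.
\]
Since $|a|\leq1$, the right hand sides add up to at most
\[
8\bigl(\|s_*\|+(\eps N+1)^{1/2}\|s\|\bigr)\|z\|.
\]
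Here $\|z\|\leq C$. Also $\|s\|^2\leq CNR^2$ by \eqref{trace} and Proposition
\ref{profile}, and $\|s_*\|=o(NR)$ by Lemma \ref{onebody}(3). So the total is
at most $(C\sqrt\eps+o(1))NR$.
\end{proof}

Let $w_n=N^{-1/2}(u_n(t_k))_k\in\R^N$. Then $(w_n,w_{n'})\to\delta_{nn'}$.
Write $\Pi_m$ for the orthogonal projection of $\R^N$ onto the span of
$w_1,\ldots,w_m$.

\begin{prop}\label{compact}
For all $\Lambda,\delta>0$ there is an $m$ such that, for large $N$,
\[
\|(1-\Pi_m)\nabla f\|\leq\delta\|f\|\qquad\forall\,f\in\cV_\Lambda.
\]
\end{prop}
\begin{proof}
Let $\Pi'$ be the orthogonal projection onto the span of the indicator vectors
of the blocks. Choose first $\theta$ and then $\eps$ small. By Lemmas
\ref{edge} and \ref{bulk}, $\|(1-\Pi')\zeta\|$ is then as small as we wish for
large $N$. We have
\[
|(1-\Pi')\eta|^2=(1+|\eta|^2)\,|(1-\Pi')\zeta|^2,\qquad|(1-\Pi')\zeta|\leq1.
\]
Since $\cE(|\eta|)\leq\cA(\eta)$, Corollary \ref{func}(2) and \eqref{bounds}
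show that $|\eta|^2$ is uniformly integrable. Hence we can achieve
$\|(1-\Pi')\eta\|\leq\delta/2$.

The number of blocks is now fixed, and polynomials are dense in
$L^2(\varrho\,dt)$. So for large $m$ and $N$, each normalized indicator vector
of a block is as close as we wish to the range of $\Pi_m$. Then
$\|(1-\Pi_m)\Pi'\eta\|\leq\delta/2$ as well.
\end{proof}

\subsection{The excitation spectrum}
Let $0=\mu_0<\mu_1\leq\mu_2\leq\cdots$ be the numbers
$\sum_{n\geq1}\nu_n\omega_n$, listed with multiplicities, where $(\nu_n)$ runs
over the finitely supported sequences of nonnegative integers. The list begins
with
\[
0,\quad1,\quad\sqrt3,\quad2,\quad\sqrt6,\quad1+\sqrt3,\quad3,\quad\sqrt{10}.
\]

\begin{thm}\label{main}
Suppose that $Nc\to\infty$ and $c^2/N\to0$. Then $\lambda_j\to\mu_j$ for every
$j\geq0$.
\end{thm}
\begin{proof}
Consider the Ornstein-Uhlenbeck operator
\[
L_\infty=\sum_{n\geq1}\bigl(-\tfrac12\partial_{y_n}^2
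+\omega_ny_n\partial_{y_n}\bigr)
\]
on polynomials in finitely many of the variables $y_1,y_2,\ldots$. It is
symmetric with respect to the product $\mathbb G$ of the centered Gaussian
measures with variances $1/(2\omega_n)$. Products of Hermite polynomials form
an orthonormal basis $Q_0=1,Q_1,Q_2,\ldots$ with $L_\infty Q_a=\mu_aQ_a$.

Write $F=(F_1,F_2,\ldots)$. Each $F_n$ has bounded moments by Corollary
\ref{func}(4). The functions $(\nabla F_n,\nabla F_{n'})$ are bounded and tend
to $\delta_{nn'}$ in probability. For a polynomial $Q$,
\[
L(Q(F))=\sum_n(\partial_nQ)(F)\,LF_n
-\frac12\sum_{n,n'}(\partial_n\partial_{n'}Q)(F)\,(\nabla F_n,\nabla F_{n'}).
\]
Proposition \ref{approx} and H\"older's inequality therefore give
\begin{equation}\label{Hermite}
(L-\mu_a)Q_a(F)\to0\quad\text{in }L^{4/3}.
\end{equation}
Taking expectations we find $\E\,Q_a(F)\to0$ for $a\geq1$. So all mixed moments
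of $F$ converge to those of $\mathbb G$, and $F$ converges to $\mathbb G$ in
law. In particular
\[
\langle Q_a(F),Q_{a'}(F)\rangle\to\delta_{aa'},\qquad
\cE(Q_a(F),Q_{a'}(F))\to\mu_a\delta_{aa'}.
\]
The min-max principle gives $\limsup\lambda_j\leq\mu_j$.

Suppose now that $\lambda_j\to\lambda<\mu_j$ along a subsequence, to which we
restrict. In the span of the first $j+1$ symmetric eigenfunctions choose $f$
with $\|f\|=1$, orthogonal to $Q_0(F),\ldots,Q_{j-1}(F)$. For large $N$ we have
$f\in\cV_\Lambda$ with $\Lambda=\mu_j$. For $a\geq j$ we can write
$f=(L-\mu_a)g$, with $g$ in the same span and $\|g\|$ bounded. By Corollary
\ref{func}(3), $g$ is bounded in $L^4$, and \eqref{Hermite} gives
$\langle f,Q_a(F)\rangle\to0$. Hence $\langle f,Q(F)\rangle\to0$ for every
polynomial $Q$. Polynomials are dense in $L^2(\mathbb G)$, so the same holds
for every bounded Lipschitz function $Q$ of finitely many variables.

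Fix $\delta>0$ with $\frac12\delta^2+4\delta\Lambda\leq\frac12$, and let $m$ be
as in Proposition \ref{compact}. In sorted coordinates put
\[
X_n=(w_n,x)-\E(w_n,x),\qquad X=(X_1,\ldots,X_m).
\]
By Corollary \ref{func}(1) and Proposition \ref{profile}(2),
\[
\|X_n-F_n\|^2\leq\tfrac12\|w_n-\nabla F_n\|^2\leq C\|Z\|^2\to0.
\]
So $X$ has a Gaussian limit law, and
\begin{equation}\label{orth}
\langle f,Q(X)\rangle\to0\qquad\text{for all bounded Lipschitz }Q.
\end{equation}

Let $\xi$ be an independent standard Gaussian vector in $\R^m$, and put
$Y=X+\sqrt\delta\,\xi$. Given $Y$, the sorted configuration has a density
$e^{-W}$ on the chamber. For large $N$ it satisfies
\[
\Hess W=4\tau+\delta^{-1}\sum_{n\leq m}w_nw_n^T\geq2+\frac1{2\delta}\Pi_m.
\]
By \eqref{BL}, Proposition \ref{compact} and \eqref{bounds},
\[
\E\Var(f\,|\,Y)\leq\tfrac12\|(1-\Pi_m)\nabla f\|^2+2\delta\|\nabla f\|^2
\leq\tfrac12.
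\]
Therefore $\E\bigl[\E(f\,|\,Y)^2\bigr]\geq\frac12$.

On the other hand, if $\varphi$ denotes the density of $\sqrt\delta\,\xi$, then
\[
\E\bigl[\E(f\,|\,Y)^2\bigr]
=\int_{\R^m}\frac{\bigl(\E[f\varphi(y-X)]\bigr)^2}{\E\,\varphi(y-X)}\,dy.
\]
For fixed $y$ the numerator tends to zero by \eqref{orth}, and the denominator
has a positive limit. The integrand is at most
$\E[f^2\varphi(y-X)]\leq\sup\varphi$. Its integral over $|y|>K$ is at most
$\|f\|_{L^4}^2\,\mathbb P(|Y|>K)^{1/2}$, which is uniformly small for large
$K$. So the integral tends to zero by dominated convergence. This contradiction
shows that $\liminf\lambda_j\geq\mu_j$.
\end{proof}

\begin{rema}
The weak coupling condition enters through Proposition \ref{profile}. Its main
role is to make the term $\|L\eta\|^2$ in \eqref{sos} negligible for linear
statistics. When $c^2/N$ has a positive limit, the kinetic energy is comparable
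to the total energy and this fails. Hydrodynamics then predicts frequencies
that depend on the Lieb-Liniger equation of state \cite{MS}. In that regime we
only have the bounds of Theorem \ref{gap}.
\end{rema}

\end{document}
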